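\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bbE}{\mathbb E}
\newcommand{\sE}{\mathsf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\FRS}{F^{\mathrm{RS}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\med}[1]{\left\langle #1\right\rangle}
\newcommand{\ts}{\widetilde\sigma}
\newcommand{\tR}{\widetilde R}

\begin{document}

\title[The quantum de Almeida--Thouless transition]
{Replica coupling and the quantum de Almeida--Thouless transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Sherrington--Kirkpatrick model in a transverse field $\Gamma$ and a longitudinal field $h>0$. When $\Gamma=0$, replica symmetry is broken at low temperature however large $h$ is. For $\Gamma>0$ it has been predicted that the ground state itself has a transition, along a \emph{quantum de Almeida--Thouless line}. We prove that this transition exists and locate it up to universal constants, at every temperature $T\ge0$. The replica-symmetric formula for the free energy, with its full dependence on imaginary time, is exact if $(\Gamma+T)e^{h^2/2}$ is large, and is false if this quantity is small. The lower bound on the pressure comes from \emph{replica coupling}, in the form used by Toninelli for pinning models. The matching upper bound holds for all values of the parameters. It rests on a Lieb--Robinson estimate, which shows that the self-overlap is invariant under translations of imaginary time.
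\end{abstract}

\maketitle

\section{Introduction}

Take $N$ quantum spins with Pauli matrices $S^x_i,S^z_i$, couple them through independent standard Gaussian variables $g_{ij}$, and apply a tilted magnetic field:
\begin{equation}\label{eq:H}
H_N=-\frac1{\sqrt N}\sum_{i<j}g_{ij}S^z_iS^z_j-\Gamma\sum_iS^x_i-h\sum_iS^z_i .
\end{equation}
For $\Gamma=0$ this is the classical Sherrington--Kirkpatrick (SK) model. Its free energy is given by the replica-symmetric (RS) formula exactly on one side of the de Almeida--Thouless (AT) line \cite{AT}. Failure beyond the line was proved in \cite{T02}, and validity up to the line only recently \cite{Lop}, see also \cite{KN}. For large $h$ the AT temperature is of order $e^{-h^2/2}$, so no longitudinal field makes the classical ground state replica symmetric.

For $\Gamma>0$ the RS solution contains a function of imaginary time, to be determined self-consistently \cite{BM,MH}. Its stability has been disputed. It was suggested in \cite{RCC} that a transverse field always restores a trivial overlap distribution. Young \cite{Y} solved the RS equations numerically and found instead an instability which survives at zero temperature, in a region of the $(\Gamma,h)$ plane bounded by a quantum AT line.

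The rigorous picture is less complete. The free energy exists and obeys a Parisi formula with operator-valued order parameter \cite{Cr,AB,MW24}, from which it is hard to read off phases. For $h=0$, spin-glass order is absent when $T>1$ \cite{LRRS} and present when $T$ and $\Gamma$ are small \cite{LMRW}. Manai and Warzel recently excluded it at all temperatures for $\Gamma>4$ \cite{MW26b}. They have also found the phase boundary for hierarchical models \cite{MW21} and for a version of the quantum SK model with a self-overlap correction \cite{MW26a}. An AT-type instability is studied in \cite{IFS}. We know of no result giving an RS phase of \eqref{eq:H} when $\Gamma$ is small and $T\to0$, which is where the quantum and the classical predictions differ.

Here we show that both phases are present at zero temperature, and that at every temperature the change from one to the other occurs for
\[
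\Gamma+T\asymp e^{-h^2/2}.
\]
This follows from two criteria involving a single spin, one sufficient and one necessary for the RS formula to hold.

The sufficient criterion uses the idea of Toninelli \cite{T08}, who adapted the quadratic replica coupling of \cite{GT} to pinning models. He bounds the difference between quenched and annealed free energies by an exponential moment of the overlap of two replicas, drawn from a suitably tilted measure without disorder. Our tilted measure is a product of one-spin path measures, centered at an approximate solution of the Thouless--Anderson--Palmer (TAP) equations. This centering is due to Bolthausen \cite{B14,B19} and was refined by Brennecke and Yau \cite{BY}. A sub-Gaussian estimate for ferromagnets then controls the two replicas uniformly in the temperature.

The opposite bound is immediate in the classical case \cite{G}, but not here. The self-overlap of a quantum spin fluctuates, and it enters the interpolation with the wrong sign. We prove enough about the self-overlaps that actually occur to reduce the bound to the solutions of the RS equations.

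\section{Model and results}

Throughout, $\beta=1/T$, $\Gamma$ and $h$ are positive. With $Z_N=\Tr e^{-\beta H_N}$, the pressure
\[
F=\lim_{N\to\infty}\frac1N\bbE\log Z_N
\]
exists \cite{Cr,MW24}. Hence so does $e_0=-\lim_N N^{-1}\bbE\min\operatorname{spec}H_N$, and
\begin{equation}\label{eq:e0}
0\le F-\beta e_0\le\log2 .
\end{equation}

Let $\T=\R/\beta\mathbb Z$ and let $(\cdot,\cdot)$ be the scalar product of $L^2(\T)$. Let $\nu$ be the measure on paths $\T\to\{\pm1\}$ which gives weight $\Gamma^n\dd t_1\cdots\dd t_n$ to each of the two paths with jumps at $t_1<\dots<t_n$, $n$ even. The Feynman--Kac formula reads
\begin{equation}\label{eq:FK}
Z_N=\int\nu^{\otimes N}(\mathrm d\sigma)\,e^{\mathcal H_N(\sigma)+h\sum_i\int\sigma_i},\qquad
\mathcal H_N(\sigma)=\frac1{\sqrt N}\sum_{i<j}g_{ij}(\sigma_i,\sigma_j).
\end{equation}
The overlap of replicas $\sigma^l,\sigma^{l'}$ is the kernel $R_{ll'}(s,t)=N^{-1}\sum_i\sigma^l_i(s)\sigma_i^{l'}(t)$. Writing $\|\cdot\|$ for the Hilbert--Schmidt norm, $\mathcal H_N$ has covariance $\frac N2\|R_{12}\|^2-\frac{\beta^2}2$. An even function $C$ on $\T$ is identified with the kernel $C(t-s)$, so that $\|C\|^2=\beta\int C^2$.

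Let $\cC$ be the cone of even non-negative functions in $L^2(\T)$. For $C\in\cC$ and $x\in\R$, set
\[
\Phi_C(x)=\log\int\nu(\mathrm d\sigma)\,e^{\frac12(\sigma,C\sigma)+x\int\sigma}.
\]
Call $\nu_{C,x}$ the corresponding probability measure, $m_C(x)$ the mean of $\sigma(0)$ under it, and $G_{C,x}(t)$ the covariance of $\sigma(0)$ and $\sigma(t)$. Then $\Phi_C'=\beta m_C$ and $m_C'(x)=\int G_{C,x}$. Put $x_q=h+\sqrt q\,z$, where $z$ is a standard Gaussian variable with expectation $\sE$. An \emph{RS solution} is a pair $(C,q)\in\cC\times[0,1]$ with
\begin{equation}\label{eq:RSeq}
C=\sE\,G_{C,x_q},\qquad q=\sE\,m_C(x_q)^2 .
\end{equation}
The RS functional and the RS pressure are
\[
\cP(C,q)=\sE\,\Phi_C(x_q)-\frac14\left(\|C+q\|^2-\beta^2q^2\right),\qquad
\FRS=\max_{\text{RS solutions}}\cP(C,q).
\]
Lemma \ref{lem:one} shows that solutions exist and that the maximum is attained. A solution which attains it is called \emph{optimal}. Uniqueness will not be needed.

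The first result is the lower bound given by replica coupling.

\begin{theorem}\label{th:low}
If an RS solution $(C,q)$ satisfies
\begin{equation}\label{eq:suff}
\sE\left[m_C'(x_q)\,\frac{m_C(x_q)}{x_q}\right]\le1,
\end{equation}
then $F\ge\cP(C,q)$.
\end{theorem}

The upper bound requires no condition.

\begin{theorem}\label{th:up}
For all $\beta,\Gamma,h>0$ one has $F\le\FRS$. If $F=\FRS$, then some optimal solution satisfies the AT condition
\begin{equation}\label{eq:AT}
\sE\left[m_C'(x_q)^2\right]\le1 .
\end{equation}
\end{theorem}

In particular $F=\FRS$ as soon as \eqref{eq:suff} holds at an optimal solution. Both criteria can be estimated in terms of
\[
\Theta=\Gamma\coth(\beta\Gamma),\qquad \max(\Gamma,T)\le\Theta\le\Gamma+T,
\]
the inverse susceptibility of an isolated spin. This gives the main result. We write $\med{\cdot}_N$ for the Gibbs average over replicas in \eqref{eq:FK}, and $q_{ll'}=R_{ll'}(0,0)$ for the usual overlap of the $z$-components.

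\begin{theorem}\label{th:main}
There are universal constants $A,a,b>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $\Theta\ge\min(2,Ae^{-h^2/2})$, then $F=\FRS$.
\item[(ii)] If $\Theta\le ae^{-h^2/2}$, then $F\le\FRS-b\beta e^{-4h^2}$. Moreover the overlap does not concentrate:
\begin{equation}\label{eq:fluct}
\limsup_{N\to\infty}\bbE\med{(q_{12}-\med{q_{12}}_N)^2}_N>0 .
\end{equation}
\item[(iii)] At zero temperature,
\[
\begin{aligned}
e_0&=\lim_{\beta\to\infty}\FRS/\beta&&\text{if }\ \Gamma\ge\min(2,Ae^{-h^2/2}),\\
e_0&<\liminf_{\beta\to\infty}\FRS/\beta&&\text{if }\ \Gamma<ae^{-h^2/2}.
\end{aligned}
\]
\end{enumerate}
\end{theorem}

Thus an arbitrarily weak transverse field makes the ground state energy replica symmetric for large $h$. For small $\Gamma$, the RS formula fails below, and holds above, a window of fields around $\sqrt{2\log(1/\Gamma)}$. The width of this window is $O(|\log\Gamma|^{-1/2})$.

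\begin{rem}\rm
The spin-glass order proved in \cite{LMRW} is the positivity of $\bbE\med{q_{12}^2}_N$ at $h=0$, which is compatible with two states related by spin flip. For $h>0$ that symmetry is absent, and \eqref{eq:fluct} rules out the scenario of \cite{RCC} in a longitudinal field.
\end{rem}

\begin{rem}\rm
We do not determine the transition surface exactly. Conditions \eqref{eq:suff} and \eqref{eq:AT} differ because one factor $m_C'(x)$ is replaced by the larger $m_C(x)/x$. Whether \eqref{eq:AT} suffices, as it does for $\Gamma=0$ \cite{Lop}, is left open. If $m_C(x)/x$ is further bounded by $m'_C(0)$, then at $\Gamma=0$ condition \eqref{eq:suff} becomes the condition $\beta^2(1-q)\le1$ of \cite{BY}.
\end{rem}

\section{Proofs}

We begin with one spin. For $C=0$,
\[
m_0(x)=\frac x{\sqrt{x^2+\Gamma^2}}\tanh\left(\beta\sqrt{x^2+\Gamma^2}\right).
\]
Since $1-\tanh s\le1/(2s^2)$, we have for $x>0$
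\begin{equation}\label{eq:m0}
1-\Theta^2/x^2\le m_0(x)\le x/\Theta .
\end{equation}

In the next lemma, the last inequality of (a) is the usual mean-field bound for ferromagnets. Part (b) extends the Kearns--Saul inequality \cite{KS}, and (c) is the Guerra--Lata{\l}a argument \cite{Tal}.

\begin{lemma}\label{lem:one}
Let $C\in\cC$, $c=\int C$ and $m=m_C$.
\begin{enumerate}
\item[(a)] $G_{C,x}\ge0$. The function $m$ is odd, strictly increasing, and concave on $[0,\infty)$. For $x\ge0$, $m_0(x)\le m(x)\le m_0(x+c\,m(x))$.
\item[(b)] For $f\in L^2(\T)$ and $x\in\R$, with $m(x)/x$ extended by continuity at $0$,
\[
\log\nu_{C,x}\left(e^{(f,\sigma-m(x))}\right)\le\frac{m(x)}{2x}(f,f).
\]
\item[(c)] The function $q\mapsto\sE\,m(x_q)^2/q$ has negative derivative. It equals $1$ at a unique point $q(C)\in(0,1)$.
\item[(d)] The function $C\mapsto\cP(C,q(C))$ attains its maximum on $\cC$, and every maximizer gives an RS solution. Hence this maximum is $\FRS$.
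\end{enumerate}
\end{lemma}

\begin{proof}
Under $\nu$, the values of $\sigma$ at $L$ equally spaced times form a ferromagnetic Ising ring. Replacing $\sigma$ in the exponent by the corresponding step function gives a finite, translation invariant ferromagnet with pair interactions. Letting $L\to\infty$, the Griffiths and GHS inequalities \cite{GHS} pass to $\nu_{C,x}$. They say that, in non-negative fields, products of spins have non-negative means and covariances, and third cumulants of spins are non-positive.

(a) These inequalities give every claim but the last. For $x>0$ and $s\in[0,1]$, GHS also gives $\partial_sm_{sC}\le c\,m_{sC}\,m_{sC}'$. The solution $x(s)$ of $m_{sC}(x(s))=M$ therefore satisfies $x'(s)\ge-cM$, so that $x(0)\le x(1)+cM$.

(b) Work in the finite ferromagnet with site-dependent field $y$. Let $\Psi(y)$ be its log-partition function, $m_u$ the magnetizations and $G_{uv}$ the covariances. For $y>0$, the map $s\mapsto m_u(sy)$ is concave and vanishes at $0$, so $\sum_vG_{uv}y_v\le m_u$. As $G_{uv}\ge0$, every vector $\xi$ satisfies
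\[
\sum_{u,v}G_{uv}\xi_u\xi_v\le\sum_{u,v}G_{uv}\,\xi_u^2\,\frac{y_v}{y_u}\le\sum_u\xi_u^2\,\frac{m_u}{y_u}.
\]
This says that $\Psi$ is concave in the variables $y_u^2$. Also $\Psi(y)\le\Psi(|y|)$ for all $y$, by expanding the exponential. The tangent plane at a constant field gives, as $L\to\infty$,
\[
\log\nu_{C,x}\left(e^{(f,\sigma)}\right)\le\frac{m(x)}{2x}\int\left((x+f)^2-x^2\right),
\]
which is the claim.

(c) One has $q\,\partial_q\sE\,m(x_q)^2=\sE[x_q\,mm'(x_q)]-h\,\sE[mm'(x_q)]$. The first term is at most $\sE\,m(x_q)^2$ by concavity. The last expectation is positive, because $h>0$ and $mm'$ is odd and positive on $(0,\infty)$. Finally $m(h)>0$ and $|m|<1$.

(d) If $C_n\to C$ weakly in $L^2$, then $(\sigma,C_n\sigma)\to(\sigma,C\sigma)$ boundedly. So $\Phi_{C_n}$, $m_{C_n}$ and, by (c), $q(C_n)$ converge. The function to be maximized is thus weakly upper semicontinuous. It is at most $\mathrm{const}+\frac\beta2\int C-\frac\beta4\int C^2$, so a maximizer $C$ exists.

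Put $q=q(C)$ and $D=\sE\,G_{C,x_q}-C$. At $(C,q)$, the derivative of $\cP$ in a direction $B$ of the first variable is $\frac\beta2\int BD$, and $\partial_q\cP=\frac\beta2\int D$. By (c), the implicit function theorem and the Griffiths inequalities, the derivative of $q(\cdot)$ in the direction $B$ is $\int Bw$ with $w\ge0$ bounded. Optimality therefore gives
\[
D+w\int D\le0\quad\text{a.e., with equality where }C>0 .
\]
If $\int D>0$ this forces $D\le0$, which is absurd. So $\int D\le0$, and then $D\ge0$ where $C>0$. Where $C=0$ we have $D\ge0$ by (a). Hence $D=0$.
\end{proof}

For $C\in\cC$, $q=q(C)$ and $0\le u\le q$, define
\[
r(u)=\sE\left[m_C(x)\,m_C(x')\right],
\]
where $x,x'$ are jointly Gaussian with mean $h$, variance $q$ and covariance $u$. By the Hermite expansion, $r$ is a power series with non-negative coefficients, and
\begin{equation}\label{eq:r}
r(0)>0,\qquad r(q)=q,\qquad r'(q)=\sE\,m_C'(x_q)^2 .
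\end{equation}

\subsection{Proof of Theorem \ref{th:low}}

The following is the replica-coupling inequality of \cite{T08,GT}, with the strength of the coupling left free.

\begin{lemma}\label{lem:rc}
Let $\mu$ be a probability measure and $Y(\sigma)$ a centered Gaussian field with bounded covariance $\Sigma$. Put $Y_t(\sigma)=\sqrt t\,Y(\sigma)-\frac t2\Sigma(\sigma,\sigma)$. For $0<t<\lambda$,
\[
\bbE\log\mu\left(e^{Y_t}\right)\ge-\frac t{2(\lambda-t)}\log\mu^{\otimes2}\left(e^{\lambda\Sigma(\sigma^1,\sigma^2)}\right).
\]
\end{lemma}

\begin{proof}
Write $\Sigma_{ll'}=\Sigma(\sigma^l,\sigma^{l'})$ and
\[
\psi(t,s)=\tfrac12\bbE\log\mu^{\otimes2}\left(e^{Y_t(\sigma^1)+Y_t(\sigma^2)+s\Sigma_{12}}\right).
\]
Let $(\sigma^3,\sigma^4)$ be a second copy of the coupled pair. Gaussian integration by parts gives
\[
\partial_t\psi-\partial_s\psi=-\tfrac14\bbE\med{\Sigma_{13}+\Sigma_{14}+\Sigma_{23}+\Sigma_{24}}\le0,
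\]
because $\Sigma$ is positive semidefinite. So $\psi(t,\lambda-t)\le\psi(0,\lambda)$. The function $\varphi(t)=\psi(t,0)$ satisfies $-\varphi'(t)=\partial_s\psi(t,0)$. By convexity in $s$, this is at most $(\psi(0,\lambda)-\varphi(t))/(\lambda-t)$. Hence $(\lambda-t)(\psi(0,\lambda)-\varphi(t))$ is non-increasing, and $\varphi(0)=0$ gives the claim.
\end{proof}

Fix the solution $(C,q)$. Write $m=m_C$ and $c=\int C=\sE\,m'(x_q)$. Complete $(g_{ij}/\sqrt N)$ to a GOE matrix $J$ by adding a diagonal of variance $2/N$. Then $\mathcal H_N=\frac12\int\sigma(t)\cdot J\sigma(t)\dd t$ up to the term $\frac\beta2\Tr J$, which is negligible.

\medskip\noindent{\sl Step 1: the center.}
Starting from $\mathbf m^{-1}=0$ and $\mathbf m^0=\sqrt q\,\mathbf 1$, define vectors in $\R^N$ by
\[
\mathbf x^{k+1}=h\mathbf 1+J\mathbf m^k-c\,\mathbf m^{k-1},\qquad \mathbf m^{k+1}_i=m(\mathbf x^{k+1}_i).
\]
We use the state evolution theorem (\cite{B14}, and \cite{FVRS} for general Lipschitz functions). It states that, for fixed $k$, the empirical law of $(\mathbf x_i^1,\dots,\mathbf x_i^{k+1})$ converges in probability, in the quadratic Wasserstein distance, to a Gaussian law. The marginals of this law are $\mathcal N(h,q)$. The covariances $u_j$ of its coordinates $j$ and $j+1$ satisfy $u_1=\sqrt q\,\sE\,m(x_q)\in[0,q]$ and $u_{j+1}=r(u_j)$.

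Since $m'(x)\le m(x)/x$, assumption \eqref{eq:suff} gives $r'(q)\le1$. With \eqref{eq:r}, this implies $r(u)>u$ on $[0,q)$, so $u_j\to q$. Fix a large $k$ and write $\mathbf x=\mathbf x^k$, $\mathbf m=\mathbf m^k$. With probability tending to one,
\begin{equation}\label{eq:TAP}
|h\mathbf 1+J\mathbf m-\mathbf x-c\,\mathbf m|\le\epsilon_k\sqrt N,\qquad\text{where }\lim_k\epsilon_k=0 .
\end{equation}

Let $\mathcal F$ be generated by $J\mathbf m^0,\dots,J\mathbf m^k$, and let $P$ project on the orthogonal complement of $\mathbf m^0,\dots,\mathbf m^k$. Each $\mathbf m^j$ is determined by the earlier products. Hence, given $\mathcal F$, the matrix $PJP$ is still a projected GOE matrix. Enlarging the probability space, we obtain a GOE matrix $J'$, independent of $\mathcal F$, with $P(J-J')P=0$.

\medskip\noindent{\sl Step 2: the tilted measure.}
Let $\mu=\bigotimes_i\nu_{C,\mathbf x_i}$ and $\ts_i=\sigma_i-\mathbf m_i$. Denote by $\tR_{ll'}$ the overlaps of the centered paths, and set
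\[
M(\sigma)=\frac1N\sum_i\frac{m(\mathbf x_i)}{\mathbf x_i}\,\ts_i\otimes\ts_i .
\]
By state evolution and the law of large numbers under $\mu$, in Hilbert--Schmidt norm $\tR_{11}$ tends to $C$ and $M$ tends to $\sE[G_{C,x_q}\,m(x_q)/x_q]$. The latter is a non-negative convolution kernel. Its operator norm is therefore its integral, which is the left side of \eqref{eq:suff}. Also, the $\mu$-mean of $\int|(1-P)\ts(t)|^2\dd t$ is at most $(k+1)\beta$. So for some deterministic $\delta_N\to0$ the set
\[
B=\Big\{\|\tR_{11}-C\|\le\delta_N,\quad\|M\|_{\rm op}\le1+\delta_N,\quad\int|(1-P)\ts|^2\le\delta_NN\Big\}
\]
has $\mu(B)\ge1/2$ on an event of $\mathcal F$ whose probability tends to one. We may include \eqref{eq:TAP} and the convergence of the empirical law in this event. Since $Z_N\ge1$, its complement can be discarded.

Write the integral \eqref{eq:FK} with respect to $\mu$. The exponent becomes
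\begin{align*}
&\sum_i\Phi_C(\mathbf x_i)-\frac12\sum_i(\ts_i,C\ts_i)+\frac12\int\ts\cdot J\ts
+\int(h\mathbf 1+J\mathbf m-\mathbf x-c\,\mathbf m)\cdot\ts\\
&\qquad+\beta\left[\tfrac12\mathbf m\cdot J\mathbf m-(\mathbf x-h\mathbf 1)\cdot\mathbf m-\tfrac c2|\mathbf m|^2\right].
\end{align*}
By \eqref{eq:TAP} and $\sE[(x_q-h)m(x_q)]=qc$, the square bracket is $N(-qc/2+O(\epsilon_k)+o(1))$. The linear term is $O(\epsilon_kN)$. On $B$, the second term is $-\frac N2\|C\|^2+o(N)$, and replacing $J$ by $J'$ in the third costs $o(N)\|J-J'\|_{\rm op}$. Let $\mu_B=\mu(\cdot\,|B)$ and $Y=\frac12\int\ts\cdot J'\ts$. Up to errors whose mean is $O(\epsilon_k)+o(1)$,
\begin{equation}\label{eq:band}
\frac1N\log Z_N\ge\sE\,\Phi_C(x_q)-\frac{\beta qc}2-\frac12\|C\|^2+\frac1N\log\mu_B\left(e^Y\right).
\end{equation}
Given $\mathcal F$, the field $Y$ is centered Gaussian with covariance $\frac N2\|\tR_{12}\|^2$.

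\medskip\noindent{\sl Step 3: two replicas.}
We claim that, for every $\lambda<1$,
\begin{equation}\label{eq:two}
\log\mu_B^{\otimes2}\left(e^{\frac{\lambda N}2\|\tR_{12}\|^2}\right)=o(N).
\end{equation}
Let $\Pi$ project on the first $L$ vectors $\phi_1,\dots,\phi_L$ of an orthonormal basis of $L^2(\T)$. Fix $\sigma^2\in B$, and let $\eta_1,\dots,\eta_L$ be independent white noises on $\T$. Then
\[
e^{\frac{\lambda N}2\|\Pi\tR_{12}\|^2}=\bbE_\eta\,e^{\sum_i(f_i,\ts^1_i)},\qquad
f_i=\sqrt{\lambda/N}\sum_{\ell\le L}\eta_\ell(\ts_i^2)\,\phi_\ell .
\]
Average over $\sigma^1$ with respect to $\mu$ and apply Lemma \ref{lem:one}(b) at each site. The result is at most
\[
\bbE_\eta\exp\Big(\frac\lambda{2N}\sum_{\ell,i}\frac{m(\mathbf x_i)}{\mathbf x_i}\,\eta_\ell(\ts_i^2)^2\Big)=\det\left(1-\lambda M(\sigma^2)\right)^{-L/2}.
\]
This is bounded uniformly in large $N$, because $\|M\|_{\rm op}\le1+\delta_N$ and $\Tr M\le4\beta m'(0)$. For the remaining modes, the Cauchy--Schwarz inequality gives
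\[
\|(1-\Pi)\tR_{12}\|^2\le\|(1-\Pi)\tR_{11}(1-\Pi)\|\,\|\tR_{22}\|.
\]
On $B\times B$ the right side tends to $\|(1-\Pi)C(1-\Pi)\|\,\|C\|$, which vanishes as $L\to\infty$. This proves \eqref{eq:two}.

Take $t<\lambda<1$. By Jensen's inequality, Lemma \ref{lem:rc} and \eqref{eq:two},
\[
\bbE\left[\log\mu_B(e^Y)\,\middle|\,\mathcal F\right]\ge\bbE\left[\log\mu_B(e^{\sqrt tY})\,\middle|\,\mathcal F\right]\ge\frac{Nt}4\|C\|^2-o(N).
\]
Insert this in \eqref{eq:band} and let $N\to\infty$, $t\to1$, $k\to\infty$. The limit is $\cP(C,q)$. \qed

\subsection{Proof of Theorem \ref{th:up}}\label{sec:up}

For a continuous even function $Q$, let $Z_N(Q,\epsilon)$ be the integral \eqref{eq:FK} restricted to $\|R_{11}-Q\|\le\epsilon$. Put
\[
F(Q)=\lim_{\epsilon\to0}\limsup_{N\to\infty}\frac1N\bbE\log Z_N(Q,\epsilon).
\]

\noindent{\sl Step 1: interpolation.}
Let $C\in\cC$ be continuous, $q=q(C)$ and $Q=C+q$. We show that, for $0\le p\le q$ and $0<\gamma<\min(1,\beta)$,
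\begin{equation}\label{eq:RSB}
F(Q)\le\cP(C,q)+\beta\left[\frac\gamma2\int_p^q(r(u)-u)\dd u+K_0\gamma^2\right],
\end{equation}
with a universal $K_0\ge1$. In particular $F(Q)\le\cP(C,q)$.

This is Guerra's one-step bound \cite{G}, used as in \cite{T02}. Let $\zeta=\gamma/\beta$ and $y_i=\sqrt p\,z_i+\sqrt{q-p}\,z_i'$, with $z_i,z_i'$ independent standard Gaussians. Let $Z_t$ be the restricted integral with exponent
\[
\sqrt t\,\mathcal H_N+\sum_i\Big[(h+\sqrt{1-t}\,y_i)\int\sigma_i+\frac{1-t}2(\sigma_i,C\sigma_i)\Big].
\]
Set $\varphi(t)=(N\zeta)^{-1}\bbE\log\bbE'Z_t^\zeta$, where $\bbE'$ acts on the $z_i'$. Integration by parts gives
\begin{align*}
4\varphi'(t)={}&\big[\|R_{11}-Q\|^2\big]_1-(1-\zeta)\big[\|R_{12}-q\|^2\big]_1-\zeta\big[\|R_{12}-p\|^2\big]_0\\
&-\|Q\|^2+\beta^2q^2-\zeta\beta^2(q^2-p^2).
\end{align*}
The brackets are disorder-averaged Gibbs expectations in which $z'$ has density proportional to $Z_t^\zeta$. The replicas share $z'$ in $[\cdot]_1$, and have independent copies of it in $[\cdot]_0$. The first line is at most $\epsilon^2$. Dropping the restriction at $t=0$, we get
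\[
F(Q)\le\cP(C,q)+\frac\beta\gamma\bbE\log\bbE'e^{\gamma\xi}-\frac{\beta\gamma}4(q^2-p^2),
\]
where $\beta\xi=\Phi_C(h+y_1)-\bbE'\Phi_C(h+y_1)$. Since $\Phi_C/\beta$ is $1$-Lipschitz, $\log\bbE'e^{\gamma\xi}\le\frac{\gamma^2}2\bbE'\xi^2+K_0\gamma^3$. Differentiation with respect to the covariance gives $\bbE\,\xi^2=\int_p^qr(u)\dd u$. This proves \eqref{eq:RSB}.

\medskip\noindent{\sl Step 2: the self-overlaps that occur.}
From now on $\med\cdot$ is the Gibbs average of the \emph{cavity system}, namely \eqref{eq:FK} with $\sqrt N$ replaced by $\sqrt{N+1}$. For a path $\varsigma$, let $\alpha_\varsigma(t)=\beta^{-1}\int\varsigma(s)\varsigma(s+t)\dd s$, and put $Q^l=N^{-1}\sum_i\alpha_{\sigma_i^l}$. In Section \ref{sec:LR} we prove that, for all $s,t$,
\begin{equation}\label{eq:inv}
\bbE\med{(R_{11}(s,t)-Q^1(t-s))^2}\to0,\qquad\bbE\med{(R_{12}(s,t)-q_{12})^2}\to0 .
\end{equation}

The mean number of jumps of $\sigma_i$ is $\beta\Gamma$ times the thermal average of $S_i^x$, hence at most $\beta\Gamma$. So the Lipschitz constant of $Q^l$ has mean at most $2\Gamma$, and $Q^l$ is tight in the uniform norm. Pass to a subsequence along which the exchangeable array $(Q^l,q_{ll'})_{l\ne l'}$ converges in law. We use the same letters for the limit, and call $\mathcal S$ the support of the law of the limiting $Q^1$.

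For $Q\in\mathcal S$ and $\epsilon>0$, the averaged Gibbs weight of $\{\|R_{11}-Q\|\le\epsilon\}$ stays bounded away from zero along the subsequence. The restricted and unrestricted log-partition functions have fluctuations $O(\sqrt N)$, by Gaussian concentration. Passing to the cavity system changes their means by $O(1)$. Therefore
\begin{equation}\label{eq:supp}
F\le F(Q)\qquad\text{for all }Q\in\mathcal S .
\end{equation}

Next we show that in the limit, almost surely,
\begin{equation}\label{eq:psd}
(q_{ll'})_{l,l'\ge1}\text{ is positive semidefinite if one sets }q_{ll}=\min Q^l .
\end{equation}
Let $\mathcal G$ be generated by the disorder and by all replicas at the times $0$ and $\beta/2$. Given $\mathcal G$, the paths $\sigma^l(t)$ and $\sigma^l(-t)$, $0\le t\le\beta/2$, are independent and have the same law. Fix $t_l\in[0,\beta/4]$ and let $v^l\in\R^N$ be the conditional mean of $\sigma^l(t_l)$.

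For $l\neq l'$, $v^l\cdot v^{l'}/N$ is the conditional mean of $R_{ll'}(t_l,t_{l'})$. By \eqref{eq:inv} it equals $q_{ll'}+o(1)$ in $L^2$. Similarly $|v^l|^2/N$ is the conditional mean of $R_{ll}(t_l,-t_l)=Q^l(2t_l)+o(1)$. Now $Q^l(2t_l)$ is close to both $R_{ll}(0,2t_l)$ and $R_{ll}(0,-2t_l)$, which are conditionally independent. So its conditional variance tends to zero, and $|v^l|^2/N=Q^l(2t_l)+o(1)$. The limiting matrix with diagonal $Q^l(2t_l)$ is thus a limit of Gram matrices. Letting the $t_l$ range over a countable dense set gives \eqref{eq:psd}. In particular $\mathcal S\subset\cC$.

\medskip\noindent{\sl Step 3: a cavity inequality.}
Fix $Q\in\mathcal S$. Put $q_0=\min Q=Q(t_0)$ and $C_0=Q-q_0$. We claim that
\begin{equation}\label{eq:cav}
q_0\ge\sE\,m_{C_0}(x_{q_0})^2 .
\end{equation}
Let $f\ge0$ be a Lipschitz function, positive at $Q$ and supported in the uniform ball of radius $\epsilon$ around $Q$. In the system of $N+1$ spins, the last spin feels the field $X(t)=h+(N+1)^{-1/2}\sum_{i\le N}g_{i,N+1}\sigma_i(t)$. Define
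\[
W(X)=\int\nu(\mathrm d\varsigma)\,e^{(X,\varsigma)}\ge1,\qquad
W^*(X)=\int\nu(\mathrm d\varsigma)\,e^{(X,\varsigma)}\alpha_\varsigma(t_0).
\]
By symmetry among the $N+1$ sites, the last spin is on average a typical one. Thus, for each $\delta>0$,
\begin{equation}\label{eq:sym}
\lim_{N\to\infty}\bbE\,\frac{\med{f(Q^1)\left(W^*(X)-Q^1(t_0)W(X)\right)}}{\med{(f(Q^1)+\delta)W(X)}}=0 .
\end{equation}

The variable $W$ has bounded second moment. So we may replace both Gibbs averages by empirical averages over $n$ replicas, with an error $O(\delta^{-1}n^{-1/2})$ uniform in $N$. Given the replicas, the fields $X^1,\dots,X^n$ are jointly Gaussian in $L^2(\T)$. By \eqref{eq:inv} their covariance converges in law in Hilbert--Schmidt norm, and its trace converges too. So the fields converge in law, jointly with the array.

The function $C_l=Q^l-q_{ll}$ is positive definite, since its mean is non-negative and its other Fourier coefficients are those of $Q^l$. By \eqref{eq:psd}, we can therefore realize the limiting fields as
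\[
X^l(t)=x_l+y_l(t).
\]
Here, given the array, $(x_l)$ is Gaussian with mean $h$ and covariance $(q_{ll'})$. The $y_l$ are centered Gaussian with covariance $C_l$, independent of each other and of $(x_l)$. Averaging over the $y_l$ in numerator and denominator costs another $O(\delta^{-1}n^{-1/2})$. It turns $W(X^l)$ into $W_l=e^{\Phi_{C_l}(x_l)}$.

Write $f_l=f(Q^l)$ and, with $0/0=0$,
\[
D_n=\frac{\sum_{l\le n}f_lW_l\left(G_{C_l,x_l}(t_0)+m_{C_l}(x_l)^2-Q^l(t_0)\right)}{\sum_{l\le n}f_lW_l},\qquad
w_{n}=\frac{\sum_{l\le n}f_lW_l}{\sum_{l\le n}(f_l+\delta)W_l}.
\]
Then \eqref{eq:sym} becomes $\lim_n\bbE[w_nD_n]=0$. By de Finetti's theorem, $n^{-1}\sum_{l\le n}f_l$ converges. The event $\mathcal E$ that its limit is positive has positive probability, and off $\mathcal E$ all $f_l$ vanish almost surely. On $\mathcal E$, $w_n\to1$ in probability as $n\to\infty$ and then $\delta\to0$. Since $|D_n|\le2$, we conclude that $\bbE D_n\to0$.

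When $f_l>0$, the functions $\Phi_{C_l}$ and $m_{C_l}$ are uniformly within $O(\epsilon)$ of $\Phi_{C_0}$ and $m_{C_0}$. Both $\Phi_{C_0}$ and $m_{C_0}^2$ increase with $|x|$, and $G\ge0$. If some $f_l$ with $l\le n$ is positive, Chebyshev's sum inequality gives
\[
D_n\ge\frac{\sum_{l\le n}f_l\,m_{C_0}(x_l)^2}{\sum_{l\le n}f_l}-q_0-O(\epsilon).
\]
Take expectations, first given the array, and let $n\to\infty$. This yields
\[
0\ge\mathbb P(\mathcal E)\left(\sE\,m_{C_0}(x_{q_0})^2-q_0-O(\epsilon)\right),
\]
and \eqref{eq:cav} follows.

\medskip\noindent{\sl Step 4: conclusion.}
For $Q\in\mathcal S$ and $0\le q\le\min Q$, a direct computation gives
\[
\frac{\mathrm d}{\mathrm dq}\cP(Q-q,q)=\frac{\beta^2}2\left(q-\sE\,m_{Q-q}(x_q)^2\right).
\]
This is negative at $0$ and, by \eqref{eq:cav}, non-negative at $\min Q$. The minimum over the interval is therefore attained at a zero of the derivative. In other words, there is $C\in\cC$ with
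\begin{equation}\label{eq:dec}
Q=C+q(C),\qquad\cP(C,q(C))=\min_{0\le q\le\min Q}\cP(Q-q,q).
\end{equation}
By \eqref{eq:supp}, \eqref{eq:RSB} and Lemma \ref{lem:one}(d),
\[
F\le F(Q)\le\cP(C,q(C))\le\FRS .
\]
If $F=\FRS$, all three are equalities, so $(C,q(C))$ is an optimal solution. If it violated \eqref{eq:AT}, then \eqref{eq:r} would give $r(u)<u$ just below $q(C)$. For small $\gamma$, \eqref{eq:RSB} would then make the middle inequality strict. \qed

\subsection{Proof of Theorem \ref{th:main}}

{\sl Part (i).} Let $(C,q)$ be an optimal solution, $m=m_C$ and $c=\int C=\sE\,m'(x_q)$. By Lemma \ref{lem:one}(a) and \eqref{eq:m0}, $m(x)/x\le1/(\Theta-c)$ whenever $c<\Theta$. So \eqref{eq:suff} holds, and $F=\FRS$, provided that
\begin{equation}\label{eq:goal}
c\le\Theta/2 .
\end{equation}
Since $\sqrt q\,c=\sE[z\,m(x_q)]\le\sqrt q$, we always have $c\le1$. This settles the case $\Theta\ge2$.

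Now let $\Theta\le2$ and $h\ge2$. The measure $m'(x)\dd x$ has total mass $2$. Since $m\ge m_0$ on $[0,\infty)$, it gives mass at most $2\Theta^2/y^2$ to $\{|x|>y\}$. For $|x|\le h/2$ the density of $x_q$ is at most that of $x_1$, because $q\le1\le|x-h|$. For $|x|>h/2$, concavity gives $m'(x)\le4(1-m(h/4))/h\le64\Theta^2/h^3$. Splitting the expectation at $|x|=1/h$ and $|x|=h/2$, we find
\[
c\le3e^{-h^2/2}+\Theta^2\left(2h^2e^{-h^2/8}+64h^{-3}\right).
\]
The parenthesis is at most $1/8$ for $h$ larger than a universal $h_0\ge2$. For such $h$, \eqref{eq:goal} holds if $\Theta\ge12e^{-h^2/2}$. Take $A=12e^{h_0^2/2}$, so that for $h\le h_0$ the hypothesis reduces to $\Theta\ge2$.

\medskip\noindent{\sl Part (ii), the pressure.}
Let $a\le1/10$ and $\theta=ae^{-h^2/2}\ge\Theta$. Take any continuous $C\in\cC$, and put $q=q(C)$, $m=m_C$. By \eqref{eq:m0}, $1-m(x)^2\le\min(1,2\theta^2/x^2)$, a function with integral $4\sqrt2\,\theta$. For $q'=1-4\theta$ the density of $x_{q'}$ is at most $\pi^{-1/2}$, so $\sE\,m(x_{q'})^2\ge q'$. Lemma \ref{lem:one}(c) gives $q\ge1-4\theta$.

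For $0\le v\le4\theta^2$,
\[
q-r(q-v)=\tfrac12\,\sE\left(m(y+y')-m(y-y')\right)^2\ge0,
\]
with $y\sim\mathcal N(h,q-v/2)$ and $y'\sim\mathcal N(0,v/2)$ independent. If $|y|\le\theta$ and $y'\ge3\theta$, the difference inside the square is at least $3/2$. The variance of $y$ lies in $[1-5\theta,1]$, and $\theta(1+h)^2$ is universally bounded. So the density of $y$ on $[-\theta,\theta]$ is at least a universal multiple of $e^{-h^2/2}=\theta/a$. It follows that $q-r(q-v)\ge c_1\theta^2/a$ for $\theta^2\le v\le4\theta^2$, with $c_1>0$ universal.

With $p=q-4\theta^2$ and $a=\min(1/10,c_1/3)$, we obtain
\[
\int_p^q(r(u)-u)\dd u\le8\theta^4-3c_1\theta^4/a\le-\theta^4 .
\]
Here $\beta\ge1/\Theta\ge1$, so we may take $\gamma=\theta^4/(4K_0)$ in \eqref{eq:RSB}. This gives
\begin{equation}\label{eq:gap}
F(C+q(C))\le\cP(C,q(C))-\Delta,\qquad\Delta=b\beta e^{-4h^2},\quad b=\frac{a^8}{16K_0}.
\end{equation}
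With \eqref{eq:supp} and \eqref{eq:dec}, this proves $F\le\FRS-\Delta$.

\medskip\noindent{\sl Part (ii), the overlap.}
We use the cavity representation of \cite{ASS}:
\[
I_N:=\bbE\log Z_{N+1}-\bbE\log Z_N=\bbE\log\med{W(X)}-\bbE\log\med{e^{Y}}.
\]
Here $Y$ is an independent centered Gaussian field with covariance $\frac12\|R_{12}\|^2+O(1/N)$.

Suppose that \eqref{eq:fluct} fails. Then $q_{12}-q_{34}\to0$ in the system of $N+1$ spins. The same holds in the cavity system, since $W\ge1$ has bounded moments. In any limit as in Section \ref{sec:up}, all $q_{ll'}$ with $l\ne l'$ therefore equal one random variable $p$. By \eqref{eq:psd}, $p\ge0$, and $\min Q^l<p$ for at most one $l$. By exchangeability there is no such $l$.

Let $\pi$ be the limiting empirical law of the $Q^l$. The $n$-replica approximation of Step 3 applies to both terms of $I_N$, because $W$ and $e^Y$ have bounded positive and negative moments. Along the subsequence, $I_N$ thus tends to
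\[
\bbE\Big[\sE\log\int e^{\Phi_{Q-p}(x_p)}\pi(\mathrm dQ)-\log\int e^{\frac14(\|Q\|^2-\beta^2p^2)}\pi(\mathrm dQ)\Big].
\]
Apply Jensen's inequality to $\pi$ tilted by the second integrand. The bracket is then at least $\inf_{Q\in\operatorname{supp}\pi}\cP(Q-p,p)$. By \eqref{eq:dec}, \eqref{eq:gap} and \eqref{eq:supp}, this is at least $F+\Delta$. So $\liminf I_N\ge F+\Delta$. This is impossible, since the Ces\`aro means of $I_N$ tend to $F$.

\medskip\noindent{\sl Part (iii).} This follows from (i), (ii) and \eqref{eq:e0}, because $\Theta$ decreases to $\Gamma$ as $\beta\to\infty$. \qed

\subsection{Proof of \eqref{eq:inv}}\label{sec:LR}

We first show that distinct spins asymptotically commute in real time. The usual Lieb--Robinson bound is of no use, since the couplings of one spin have absolute sum of order $\sqrt N$. Bounds which exploit the randomness are known for states that do not depend on the couplings \cite{CL,Ch}. We need one for the Gibbs state, which does.

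Let $H$ be the Hamiltonian of the cavity system and $Z=\Tr e^{-\beta H}$. For $V\subset\{1,\dots,N\}$, let $H_V$ be obtained from $H$ by deleting every term containing an $S^z_j$ with $j\notin V$. Put $Z_V=\Tr e^{-\beta H_V}$. Then
\begin{equation}\label{eq:ZV}
Z_V\ge Z_{V\setminus\{j\}},\qquad\bbE[Z/Z_V]\le e^{(\beta h+\beta^2/2)(N-|V|)}.
\end{equation}
The first bound follows from the symmetry $\sigma_j\to-\sigma_j$ and Jensen's inequality in the path integral. The second follows by integrating out the deleted couplings.

A \emph{word} is a finite product of factors $S_k^z$, $e^{\mathrm isH_U}$ and $e^{-\ell H}$. Here $k$, $U$, $s\in\R$ and $\ell\ge0$ are deterministic, and the $\ell$'s add up to $\beta/2$. The \emph{duration} of the word is the sum of the $|s|$. By H\"older's inequality for Schatten norms, every word $w$ satisfies $\|w\|^2\le Z$.

\begin{lemma}\label{lem:LR}
For every $t\in\R$ and $\tau>0$, uniformly over words of duration at most $\tau$,
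\[
\lim_{N\to\infty}\bbE\left[\frac1Z\left\|[S_2^z,e^{\mathrm itH}S_1^ze^{-\mathrm itH}]\,w\right\|^2\right]=0 .
\]
\end{lemma}

\begin{proof}
We treat $t\ge0$, the other case being identical. Constants $K$ depend on $\tau,\beta,h$ only. Write $O_V(t)=e^{\mathrm itH_V}S_1^ze^{-\mathrm itH_V}$. For $0\le t\le\tau$, put
\[
\varepsilon_n(t)=\sup\left(\bbE\left[\|[S_j^z,O_V(t)]\,w\|^2/Z_V\right]\right)^{1/2}.
\]
The supremum is over sets $V\ni1$ with $N-n$ elements, over $j\in V\setminus\{1\}$, and over words of duration at most $\tau-t$. By \eqref{eq:ZV}, $\varepsilon_n\le2e^{Kn}$. Since $\tau$ is arbitrary, it suffices to show that $\varepsilon_0(t)\to0$.

Let $U=V\setminus\{j\}$. The operator $O_U(s)$ does not act on spin $j$. With $c_k(s)=[S_k^z,O_U(s)]$, Duhamel's formula gives
\[
O_V(t)-O_U(t)=-\frac{\mathrm i}{\sqrt{N+1}}\int_0^te^{\mathrm i(t-s)H_V}S_j^z\sum_{k\in U}g_{jk}\,c_k(s)\,e^{-\mathrm i(t-s)H_V}\dd s .
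\]
Take the commutator with $S_j^z$, multiply by $w$, and use $Z_V\ge Z_U$. We are left with two terms, each the integral over $s$ of the $L^2$ norm of
\[
N^{-1/2}\sum_{k\in U}g_{jk}u_k,\qquad u_k=c_k(s)\,w'/\sqrt{Z_U}.
\]
Here $w'$ is a word of duration at most $\tau-s$.

The $L^2$ norm of $u_k$ is at most $\varepsilon_{n+1}(s)$ for $k\ne1$, and at most $2e^{K(n+1)}$ for $k=1$. Only $w'$ depends on the couplings $g_{jl}$. By Duhamel's formula again, $\partial_lw':=\partial w'/\partial g_{jl}$ is an integral of words of the same duration, against a deterministic measure of total variation at most $(\tau+\beta)N^{-1/2}$. So $\partial_lu_k$ obeys the bounds just given for $u_k$, multiplied by $KN^{-1/2}$.

Two Gaussian integrations by parts give
\[
\bbE\Big\|\sum_k(g_{jk}u_k-\partial_ku_k)\Big\|^2\le\sum_k\bbE\|u_k\|^2+\sum_{k,l}\bbE\|\partial_lu_k\|^2 .
\]
Bounding $\sum_k\partial_ku_k$ by the triangle inequality, we obtain
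\[
\varepsilon_n(t)\le K\int_0^t\varepsilon_{n+1}(s)\dd s+Ke^{Kn}N^{-1/2}.
\]
After $n$ iterations, $\limsup_N\varepsilon_0(t)\le2e^{Kn}(Kt)^n/n!$. Let $n\to\infty$.
\end{proof}

We now pass to imaginary time. For $i=1,2$, let $f_i$ be a product of finitely many values of the path $\sigma_i$. Let $f_1^u$ be $f_1$ with all times shifted by $u$, and let $\xi_N\in[-1,1]$ be any function of the disorder. We claim that
\begin{equation}\label{eq:shift}
\chi_N(u):=\bbE\left[\xi_N\med{f_1^uf_2}\right]\quad\text{satisfies}\quad\chi_N(u)-\chi_N(0)\to0 .
\end{equation}

Cut the real line at the discrete set of $u$ for which a time of $f_1^u$ meets a time of $f_2$. Between two cuts the cyclic order of the times is fixed. There, $Z\med{f_1^uf_2}$ is the trace of a product of operators $S_1^z$, $S_2^z$ and $e^{-\ell H}$, with the $\ell$'s affine in $u$ and adding up to $\beta$. This expression is holomorphic in the vertical strip over the interval: adding $\mathrm iy$ to $u$ replaces each $S_1^z$ by $e^{\mathrm iyH}S_1^ze^{-\mathrm iyH}$. By H\"older's inequality, the extension of $\chi_N$ is bounded by $1$.

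On the line between two strips, the two boundary values differ by the exchange of boundedly many adjacent pairs of operators. By cyclicity of the trace, each exchange contributes
\[
\pm\,\bbE\left[\xi_NZ^{-1}\Tr\left(w_1\,[S_2^z,e^{\mathrm iyH}S_1^ze^{-\mathrm iyH}]\,w_2\right)\right],
\]
with words $w_1,w_2$ of duration $O(|y|)$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:LR}, the jumps of $\chi_N$ across these lines tend to zero, pointwise and boundedly.

By Montel's theorem, every subsequence of $\chi_N$ has a further subsequence converging in the open strips. The limit satisfies the Cauchy--Riemann equations on all of $\mathbb C$ in the sense of distributions. It is bounded, hence constant by Liouville's theorem. On the real line the $\chi_N$ are uniformly Lipschitz, because each path jumps at mean rate at most $\Gamma$. So the convergence extends to the cuts, and \eqref{eq:shift} follows.

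Take $f_i=\sigma_i(s)\sigma_i(t)$ and $\xi_N=1$. By symmetry among the sites and stationarity in time,
\[
\bbE\med{(R_{11}(s+u,t+u)-R_{11}(s,t))^2}=2(\chi_N(0)-\chi_N(u))+O(1/N)\to0 .
\]
Averaging over $u$ gives the first half of \eqref{eq:inv}. With $f_i=\sigma_i(0)$ and $\xi_N=\med{\sigma_1(0)\sigma_2(0)}$, the same identity holds for $\bbE\med{(R_{12}(u,t)-R_{12}(0,t))^2}$. Using it once in each time variable gives the second half. \qed

\end{document}
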